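\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\x}{\mathbf x}
\newcommand{\dirac}{\boldsymbol\delta}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Ll}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\sF}{\mathsf F}
\newcommand{\sN}{\mathsf N}

\begin{document}

\title[Sharp Strichartz estimates inside strictly convex domains]{Sharp Strichartz estimates for the wave equation inside strictly convex domains}
\author{Claude}
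\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Dirichlet wave equation on compact manifolds of dimension $d\ge2$ with smooth strictly convex boundary, we determine the largest possible loss of derivatives in every Strichartz estimate. This gives the range of the scale invariant estimates, up to its boundary. The fixed time decay rate is known to lose $1/4$. We show that after integration in time the loss is $1/10$, $1/9$ and $1/16$ in dimensions $2$, $3$ and $4$, and that it disappears for $d\ge5$. Optimality in dimensions $3$ and $4$ comes from a new counterexample, which occurs in a convex body of Euclidean space.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,g)$ be a compact connected Riemannian manifold of dimension $d\ge2$ with smooth boundary, and let $\Delta$ be its Dirichlet Laplacian. We study the space-time integrability of solutions to
\begin{equation}\label{WE}
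(\partial_t^2-\Delta)u=0,\qquad u|_{\partial\Omega}=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{equation}
For $2\le q,r\le\infty$ put
\[
\beta=d\Big(\frac12-\frac1r\Big)-\frac1q,\qquad \vs=\frac{d-1}2\Big(\frac12-\frac1r\Big)-\frac1q,
\]
and call $(q,r)$ admissible if $\vs\ge0$. For small $h>0$ let
\[
\mathcal C(h)=\big\|e^{it\sqrt{-\Delta}}\,\mathbf 1_{[1,2]}(h\sqrt{-\Delta})\big\|_{L^2(\Omega)\to L^q([0,1];L^r(\Omega))}.
\]
Data focused at an interior point show that $\mathcal C(h)\gtrsim h^{-\beta}$. When there is no boundary, $\mathcal C(h)\lesssim h^{-\beta}$ for all admissible pairs, apart from a logarithm at $(d,q,r)=(3,2,\infty)$; see \cite{Ka,MSS,KT}.

With a boundary, Blair, Smith and Sogge \cite{BSS} proved the same bound on a smaller set of pairs, and asked for the sharp range. That some restriction is needed was discovered by Ivanovici \cite{Iv1,Iv2}, using waves that reflect many times along a convex boundary. From now on $\partial\Omega\ne\emptyset$ is \emph{strictly convex}: its second fundamental form $\mathrm{II}$ is positive definite. In this setting Ivanovici, Lascar, Lebeau and Planchon \cite[Theorem 1.1, Remark 1.4]{ILLP}, after the model case \cite{ILP1}, proved that for $\varkappa\in C_0^\infty(0,\infty)$ and $|t|\le T_0$,
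\begin{equation}\label{disp}
\|\varkappa(-h^2\Delta)e^{it\sqrt{-\Delta}}\|_{L^1\to L^\infty}\lesssim h^{-d}(h/|t|)^{\frac{d-1}2-\frac14}.
\end{equation}
They also proved that the loss $1/4$ is optimal. What can be improved is their Strichartz theorem \cite[Theorem 1.5]{ILLP}. It gives the scale invariant estimate for $d\ge3$ when
\begin{equation}\label{gamma}
\frac1q\le\Big(\frac{d-1}2-\gamma\Big)\Big(\frac12-\frac1r\Big)
\end{equation}
with $\gamma>\frac14-\frac1{4d}$. The same range was recently obtained for the Neumann condition \cite{IS}. For $d=2$ one has $\gamma=1/6$ by \cite{BSS}. On the two dimensional Friedlander model, $\gamma=1/9$ is sufficient \cite{ILP2} and $\gamma\ge1/10$ is necessary \cite{ILP3}. In higher dimensions the known necessary condition is $\vs\ge\frac16(\frac14-\frac1r)$, see \cite{Iv2,ILP3}.

We close these gaps. Define
\[
\vs_0=\frac16\Big(\frac12-\frac1r-\frac1q\Big)\ \text{ if }d=2,\qquad
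\vs_0=\frac29\Big(\frac14-\frac1r\Big)_+\ \text{ if }d\ge3,\qquad \ell=(\vs_0-\vs)_+ .
\]

\begin{thm}\label{main}
Let $\partial\Omega$ be strictly convex and let $(q,r)$ be admissible. Then $\mathcal C(h)\le C_\eps h^{-\beta-\ell-\eps}$ for every $\eps>0$. If $\vs>\vs_0$, then $\mathcal C(h)\le Ch^{-\beta}$.
\end{thm}

Note that $\ell=0$ for all admissible pairs if $d\ge5$, and for those with $r\le4$ if $d=3,4$. In these cases the Euclidean estimates hold with an arbitrarily small loss. This includes the $L^4$ estimate in dimension three, and the Keel--Tao endpoint for $d\ge5$. In the other cases the loss $\ell$ does occur.

\begin{thm}\label{optimal}
If $d=2$, then $\mathcal C(h)\gtrsim h^{-\beta-\ell}$ for every admissible pair and every $\Omega$ with strictly convex boundary. If $d=3,4$, there is a smooth bounded strictly convex domain of $\R^d$ on which the same lower bound holds for every admissible pair.
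\end{thm}

The Littlewood--Paley inequality on domains \cite{IP} turns Theorem \ref{main} into a statement in the Sobolev spaces $H^\beta$ of the Dirichlet Laplacian.

\begin{cor}
If $\vs>\vs_0$ and $r<\infty$, the solution of \eqref{WE} satisfies, for every finite $T$,
\[
\|u\|_{L^q([0,T];L^r(\Omega))}\le C_T\big(\|u_0\|_{H^\beta}+\|u_1\|_{H^{\beta-1}}\big).
\]
\end{cor}

The infimum of the values of $\gamma$ allowed in \eqref{gamma} for all strictly convex $\Omega$ is therefore as follows.
\[
\begin{array}{l|cccc}
 &d=2&d=3&d=4&d\ge5\\ \hline
\text{upper bound from \cite{BSS,ILLP}}&1/6&1/6&3/16&(d-1)/(4d)\\
\text{exact value}&1/10&1/9&1/16&0
\end{array}
\]

\begin{rmq}
Two questions are left open. We do not decide when the factor $h^{-\eps}$ can be removed if $\vs\le\vs_0$. For $d=3,4$ and $r>4$, the counterexample uses a relation between curvatures along one boundary geodesic, so a particular domain such as the ball might have a smaller loss.
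\end{rmq}

The paper is organized as follows.
\begin{itemize}
\item Section \ref{secpar} expands an arbitrary wave, near a glancing point, in the Melrose--Taylor quasimodes. The sum over modes, its Airy--Poisson transform and the decomposition in the angle of incidence come from \cite{ILLP}. We read the coefficients off the Neumann data, which gives the $L^2$ control that we need. We also decompose in the distance to the turning point, as is done for eigenfunctions in \cite{KoT} and, on the ball, in \cite{GMSZZ}.
\item Section \ref{secker} shows that the loss of each piece in $L^1\to L^\infty$ is compensated by a gain in space-time $L^2$. This is enough when $d=2$ or $r\le4$.
\item Section \ref{secinc} bounds the measure of the pairs of points at which the kernel is large. In \cite{ILP2} such points occur at few times. This fails for $d\ge3$, because the time between reflections depends on the direction. We use instead a counting argument in the manner of Kolasa and Wolff \cite{KW}.
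\item Section \ref{secstr} proves Theorem \ref{main}.
\item Section \ref{seccex} proves Theorem \ref{optimal}. For $d=2$ we transplant the example of \cite{ILP3}. For $d=3,4$ we use that normal and tangential dispersion have opposite signs and can cancel, as for the nonelliptic Schr\"odinger equation \cite{RVV}.
\end{itemize}

We write $X\lesssim Y$ for $X\le CY$ with $C$ independent of $h$ and of all dyadic parameters, and $X\sim Y$ for the two sided bound. A small $\eps>0$ is fixed, and $X\lessapprox Y$ means $X\le C_\eps h^{-C\eps}Y$ with $C$ independent of $\eps$. Negligible means $O(h^\infty)$. The Dirac mass is $\dirac$.

\section{A parametrix construction}\label{secpar}

\subsection{Quasimodes}
Extend the metric across the boundary and use boundary normal coordinates $\x=(x,y)$, with $x>0$ in $\Omega$. Fix a unit covector $\eta_0$ of $\partial\Omega$ at $y=0$. The following theorem is due to Melrose and Taylor \cite[Chapter 4]{MT}; see also \cite{Zw}, and \cite[Theorem 2.1]{ILLP} for the stationary form. We restrict their homogeneous phases to frequency one.

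\begin{thm}\label{MT}
Near the origin of the variables $(\x,\vt,A)\in\R^d\times\R^{d-2}\times\R$ there are smooth real functions $\phi,Z$, and classical symbols $p_0,p_1$ of order zero in $\hbar$, with these properties.
\begin{itemize}
\item $Z=A-xe$ with $e>0$, the symbol $p_0$ is elliptic, and $p_1|_{x=0}=0$.
\item $\phi_0=\phi|_{x=0}$ vanishes at $y=0$, $d_y\phi_0(0)=\eta_0$, and $\det\partial_y\partial_{(\vt,A)}\phi_0\ne0$.
\item $|d\phi|^2+Z|dZ|^2=1$ and $\langle d\phi,dZ\rangle=0$, in $\{Z\ge0\}$ and to infinite order at $x=0$.
\item For any solution $\mathcal A$ of Airy's equation, evaluated at $-\hbar^{-2/3}Z$, the function $G_{\mathcal A}=e^{i\phi/\hbar}(p_0\mathcal A-i\hbar^{1/3}p_1\mathcal A')$ satisfies
\[
(\hbar^2\Delta+1)G_{\mathcal A}=e^{i\phi/\hbar}(r_0\mathcal A+\hbar^{1/3}r_1\mathcal A'),\qquad r_j=O(\hbar^\infty)+O\big(\min(|x|,Z_-)^\infty\big).
\]
\end{itemize}
\end{thm}

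The eikonal equations and their first $x$-derivative give
\begin{equation}\label{eik}
\phi=\phi_0+O(x^2),\qquad |d\phi_0|^2+Ae^2|_{x=0}=1,\qquad e^3=2\,\mathrm{II}(\nabla\phi_0,\nabla\phi_0)\ \text{ at }x=A=0.
\end{equation}

We recall some facts on Airy functions. Let $\mathsf B=Bi+iAi$ and write $\mathsf B(-\omega)=M(\omega)e^{iL(\omega)/2}$. The function $L$ increases from $0$ to $\infty$, and $L(\omega_k)=2\pi k$ at the zeros $-\omega_k$ of $Ai$. On $\omega\ge1$, $M$ is an elliptic symbol of order $-1/4$ and $L-\frac43\omega^{3/2}-\frac\pi2$ is a symbol of order $-3/2$. The product
\[
\Pi(\omega)=(Ai\,\mathsf B)(-\omega)=M^2(e^{iL}-1)/(2i)
\]
is an elliptic symbol of order $-1/2$ on $\omega\le2$.

Fix $\rho_0\in[1,2]$. For $\xi=(\rho,\vt,A)$ near $\xi_0=(\rho_0,0,0)$ we set
\[
\hbar=h/\rho,\qquad \omega=\hbar^{-2/3}A,\qquad A_k=\hbar^{2/3}\omega_k,\qquad \Phi=\phi+\sigma^3/3-\sigma Z.
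\]
Then $G_{Ai}=(2\pi)^{-1}\hbar^{-1/3}\int e^{i\Phi/\hbar}(p_0+\sigma p_1)\,d\sigma$. Let $a$ be the product of $p_0+\sigma p_1$, of a cutoff in $(\x,\xi)$ equal to one near $(0,\xi_0)$, and of a cutoff in $\sigma$ equal to one near the critical points. We take the support of $a$ as small as needed, independently of $h$. Define
\[
\J H(t,\x)=h^{-\frac{d+1}2}\int e^{i\rho(t+\Phi)/h}\,a\,H(\xi,\sigma)\,d\xi\,d\sigma,\qquad \K F=\J(F\otimes1),
\]
and, for $c=(c_k(\rho,\vt))_{k\ge1}\in\ell^2L^2$,
\[
\Pp c=\K\Big(\sum_k h^{1/2}A_k^{-1/4}c_k\,\dirac(A-A_k)\Big).
\]
Modulo negligible terms, $\Pp c$ vanishes at $x=0$ and solves the wave equation where the cutoff equals one.

\subsection{Expansion of a wave in quasimodes}
Let $\mathbf p=(0,0;\rho_0,\rho_0\eta_0)\in T^*(\R\times\partial\Omega)$. A tangential cutoff is a semiclassical pseudodifferential operator in $(t,y)$ with compactly supported symbol. Its kernel is dominated by an approximate identity, so it is bounded on $L^qL^r$.

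\begin{prop}\label{rep}
There is a tangential cutoff $B$, equal to the identity near $\mathbf p$, with the following property. If $u=e^{it\sqrt{-\Delta}}\mathbf 1_{[1,2]}(h\sqrt{-\Delta})u_0$ and $\|u_0\|_2=1$, there is $c$ with $\|c\|\lesssim1$ such that $B(u-\Pp c)$ is negligible, uniformly for small $x\ge0$.
\end{prop}

\begin{proof}
Extend $u$ by zero and let $P=h^2(\partial_t^2-\Delta)$. Then $Pu=-h\,\mathsf n\otimes\dirac(x)$, where $\mathsf n=h\partial_xu|_{x=0}$ is bounded in $L^2_{loc}$ by Rellich's identity. By strict convexity, the free bicharacteristic over $\mathbf p$ lies locally in $\{x<0\}$, except for its point of contact. We use the following fact twice.

(U) \emph{Let $v$ be polynomially bounded in $H^1_{loc}$, with $Pv=\mathsf n_1\otimes\dirac(x)+O(h^\infty)$ and $\mathbf p\notin WF_h(\mathsf n_1)$. If one point of this bicharacteristic is outside $WF_h(v)$, then $Bv$ is negligible in $H^1$ near $x=0$, for $B$ supported close to $\mathbf p$.}

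Indeed, propagation of singularities removes the point of contact from $WF_h(v)$. At all other points over $\mathbf p$, infinite normal frequency included, $P$ is elliptic.

\emph{Step 1: a single layer potential.} Put
\[
\mathcal W=\hbar^{-1/3}\mathsf B(-\omega)G_{Ai}\ \ (x\ge0),\qquad \mathcal W=\hbar^{-1/3}Ai(-\omega)G_{\mathsf B}\ \ (x\le0),
\]
and $w_F=h^{-d/2}\int e^{it\rho/h}\mathcal WF\,d\xi$. On each side the argument of $Ai$ exceeds that of $\mathsf B$. Their products are thus bounded by $h^{-C}\exp(-c\min(|x|,Z_-)^{3/2}/h)$, and the errors $r_j$ contribute $O(h^\infty)$. Moreover $\mathcal W$ is continuous at $x=0$, and the jump of $\hbar\partial_x\mathcal W$ is $e^{i\phi_0/\hbar}(ep_0-i\hbar\partial_xp_1)$ times the Wronskian of $\mathsf B$ and $Ai$. Hence
\[
Pw_F=-h\,T_1F\otimes\dirac(x)+O(h^\infty),\qquad w_F|_{x=0}=h^{-1/3}T_0(\Pi F).
\]
Here $T_0,T_1$ are elliptic Fourier integral operators of order zero with phase $\rho(t+\phi_0)$. Their canonical transformation sends $(\xi_0,0)$ to $\mathbf p$.

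Choose $F$ supported close to $\xi_0$, with $\|F\|_2\lesssim1$ and $T_1F=\mathsf n$ microlocally near $\mathbf p$. At a small fixed $x<0$, the phase of $w_F$ is $\rho(t+\phi+\frac23Z^{3/2})$, whose $x$-derivative is negative by \eqref{eik}. So $WF_h(w_F)$ misses a point on the half of the bicharacteristic with positive normal frequency. Apply (U) to $u-w_F$ and take the trace at $x=0$. We get $(\xi_0,0)\notin WF_h(\Pi F)$.

\emph{Step 2: division by $\Pi$.} Replace $A$ by the coordinate $\alpha=h^{2/3}\omega$. Put $\alpha_k=h^{2/3}\omega_k$ and $\widehat F(\lambda)=(2\pi h)^{-1/2}\int e^{i\alpha\lambda/h}F\,d\alpha$. Apply to $F$ a pseudodifferential cutoff in $(\rho,\vt)$ and a narrow cutoff in $\alpha$; both commute with $\Pi$. This gives $F_1$, equal to $F$ microlocally near $(\xi_0,0)$, such that $\widehat{\Pi F_1}$ is negligible for $|\lambda|\le\lambda_0$. The constant $\lambda_0>0$ does not depend on the width of the cutoff in $\alpha$. So $\Pi F_1=H_-+H_++O(h^\infty)$, with $\widehat H_\pm$ rapidly decreasing and supported in $\pm\lambda\ge\lambda_0$.

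Let $E_\pm=\chi(\alpha)/\Pi(\omega\pm i0)$, where $\chi\in C_0^\infty$ equals one near the support of $F_1$. On $\omega\le2$, $1/\Pi$ is a symbol. On $\omega\ge1$,
\[
E_+=-2i\chi M^{-2}\sum_{n\ge0}e^{inL},\qquad E_-=2i\chi M^{-2}\sum_{n\ge1}e^{-inL}.
\]
Since $L'>0$, integration by parts in $\omega$ shows that $\widehat E_\pm$ is negligible for $\pm\lambda\ge\lambda_0/2$. Now
\[
F_1=E_+\Pi F_1=E_+H_-+E_-H_++(E_+-E_-)H_++O(h^\infty).
\]
The first two terms have negligible transforms on $|\lambda|\le\lambda_0/2$, and $E_+-E_-$ is a combination of Dirac masses at the $\alpha_k$. So on this interval
\[
\widehat F_1=\sum_k c_k(\rho,\vt)e^{i\alpha_k\lambda/h}+O(h^\infty).
\]
The gaps $(\alpha_{k+1}-\alpha_k)/h\sim\alpha_k^{-1/2}$ are much larger than $1/\lambda_0$ if $\chi$ has small support. Ingham's inequality gives $\|c\|\lesssim1$.

\emph{Step 3.} Let $F_2=(2\pi h)^{1/2}\sum c_k\dirac(\alpha-\alpha_k)$. Then $T_1F_2=\mathsf n$ near $\mathbf p$, and $w_{F_2}=0$ for $x<0$ because $Ai(-\omega_k)=0$. So (U) applies to $u-w_{F_2}$. The error is also uniformly negligible, as $B$ bounds the tangential frequencies. Finally $|\mathsf B(-\omega_k)|\sim\omega_k^{-1/4}$, so $w_{F_2}=\Pp c+O(h^\infty)$ in $x\ge0$ once the $c_k$ are multiplied by bounded factors.
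\end{proof}

The other regions of phase space are classical \cite[Chapter IX]{Ta}. Near an elliptic boundary point, $u$ is negligible. Near an interior point or a hyperbolic boundary point, $u$ is microlocally the restriction of one or two waves on the extended manifold, with data bounded in $L^2$, and the boundaryless estimates apply. By compactness, it remains to estimate $\Pp:\ell^2L^2\to L^qL^r$ on $|t|\le1$, $x\ge0$.

\subsection{Free estimates}
In kernels, a tilde marks the second point: $z=(t,\x)$, $\tilde z=(\tilde t,\tilde\x)$, $\tilde\Phi=\Phi(\tilde\x,\vt,A,\tilde\sigma)$, and so on. For $\chi\in C_0^\infty(\R)$ and $h^{1/3}\le\nu\le1$, let $\K_\nu F=\J(\chi(\rho\sigma/\nu)F)$. This family includes $\K$.

\begin{lemma}\label{free}
The operator $\J$ is bounded on $L^2(\R^{d+1})$. As an operator on $L^2$, $\K_\nu$ has norm
\begin{enumerate}
\item $\lesssim\nu^{1/2}$ into $L^2L^2$, and $\lesssim(h^{-d}\nu)^{1/2}$ into $L^\infty L^\infty$;
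\item $\lesssim h^{-\beta}$ into $L^qL^r$ for admissible $(q,r)$, with a logarithm if $(d,q,r)=(3,2,\infty)$;
\item $\lessapprox h^{-3/4}\nu^{1/4}$ into $L^2L^\infty$, if $d=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $x=0$ the $(t,x,y)$-gradient of the phase is $\rho(1,\sigma e,d_y\phi_0)$, a local diffeomorphism in $(\xi,\sigma)$. H\"ormander's $L^2$ theorem bounds $\J$, and the first part of (1) follows. The second part is Cauchy--Schwarz in $\xi$ and Plancherel in $\sigma$, since $\partial_AZ\sim1$.

For (2), write $\chi(\rho\sigma/\nu)$ as a superposition of the functions $e^{i\rho\sigma v/h}$. The total mass is bounded, and the mass of $|v|\ge h^{1/2}$ is negligible. So we may treat $\K$ with $Z$ replaced by $Z-v$, $|v|\le h^{1/2}$. In the kernel of $\K\K^*$, stationary phase in $(A,\tilde\sigma)$ applies and gives
\[
h^{-d}\int e^{i\rho(t-\tilde t+(\x-\tilde\x)\cdot\theta)/h}\,\mathfrak a\;d\rho\,d\vt\,d\sigma
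\]
with smooth $\theta,\mathfrak a$. For $\x=\tilde\x$ and $v=0$, we have $\theta=d_\x\Phi|_{Z=\sigma^2}$. By the eikonal equations, $(\vt,\sigma)\mapsto\theta$ then parametrizes a piece of the unit sphere. In general it parametrizes a nearby hypersurface. So the kernel is $O(h^{-d}\langle(t-\tilde t)/h\rangle^{-(d-1)/2})$, and at $t=\tilde t$ it decays rapidly in $|\x-\tilde\x|/h$. Now (2) follows from \cite{KT}.

For (3), it suffices to show that the kernel of $\K_\nu\K_\nu^*$ is negligible for $|t-\tilde t|\ge h^{-3\eps}\nu$. Then the $L^4L^\infty$ bound and H\"older's inequality on intervals of that length conclude. Integration by parts in $\sigma,\tilde\sigma$ localizes smoothly to $|Z|,|\tilde Z|\le h^{-\eps}\nu^2$. There $|x-\tilde x|\lesssim h^{-\eps}\nu^2+|y-\tilde y|$. If $|y-\tilde y|\ge h^{-2\eps}\nu$, then $|\partial_A(\Phi-\tilde\Phi)|\sim|y-\tilde y|$, and we integrate by parts in $A$. Otherwise we integrate by parts in $\rho$.
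\end{proof}

\subsection{Low modes, decomposition and short times}

\begin{lemma}\label{geom}
Assume that $y\ne\tilde y$ and $x^2+\tilde x^2\ll|y-\tilde y|$. Then one of the following holds.
\begin{enumerate}
\item $|\partial_\vt(\phi-\tilde\phi)|\gtrsim|y-\tilde y|$ on the support of $a$.
\item $|\phi-\tilde\phi|\sim|\partial_A(\phi-\tilde\phi)|\sim|y-\tilde y|$ near the support of $a$, and $(\phi-\tilde\phi)/|y-\tilde y|$ has a unique critical point $\vt_c(A)$, which is small and uniformly nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
With $v=(y-\tilde y)/|y-\tilde y|$, the quotient is close in $C^\infty$ to $v\cdot d_y\phi_0(0,\vt,A)$. By \eqref{eik}, $\vt\mapsto d_y\phi_0(0,\vt,0)$ parametrizes the unit sphere near $\eta_0$, and $\partial_Ad_y\phi_0$ is transverse to it. So (2) holds if $\pm v$ is close to the vector dual to $\eta_0$, and (1) holds otherwise.
\end{proof}

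In case (2), which is the only case if $d=2$, let $W(A)$ be the critical value of $\phi-\tilde\phi$. We will use that, along $A=A_k(\rho)$, any function $G(A)$ satisfies
\begin{equation}\label{rho2}
\partial_\rho^2(\rho G)=-\frac{2A}{9\rho}(G'-2AG'').
\end{equation}

\emph{Low modes.} The $k$-th term of $\Pp$ is $h^{-\frac{d-1}2-\frac13}\int e^{i\rho(t+\phi_0)/h}\mathfrak a\,c_k\,d\rho\,d\vt$. Here $\mathfrak a$ is smooth in $(h^{-2/3}x,y,\rho,\vt)$ and rapidly decreasing in $h^{-2/3}x\ge0$, with bounds polynomial in $k$. At fixed time this operator has norm $O(k^C)$ on $L^2$. To its $TT^*$ kernel we apply Lemma \ref{geom}, stationary phase in $\vt$, and van der Corput's lemma in $\rho$ with \eqref{rho2}. If $|t-\tilde t|\gg|y-\tilde y|$ we integrate by parts in $\rho$ instead. With $T=|t-\tilde t|/h$, the kernel is bounded by
\[
k^Ch^{-d+\frac13}\langle T\rangle^{-\frac{d-2}2}\langle h^{2/3}T\rangle^{-\frac12}\lesssim k^Ch^{-d}\min\big(h^{1/3},T^{-\frac{d-1}2}\big).
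\]
By interpolation and Young's inequality, the modes $k\lesssim h^{-\eps}$ contribute $\lessapprox h^{-\beta}$ for all admissible pairs. If $\vs>0$ they contribute $\lesssim h^{-\beta}$, provided $\eps$ is small.

\emph{The other modes.} Decompose smoothly and dyadically into $A\sim\delta^2$, with $\delta^3\ge h^{1-\eps}$. Decompose in $\rho\sigma$ into one piece $|\sigma|\lesssim\nu=h^{1/3}$ and dyadic pieces $\pm\sigma\sim\nu$, each with a fixed sign. Thus $\delta$ is the angle of incidence and the time between two reflections, and $\nu^2$ is the distance to the turning point. By nonstationary phase in $\sigma$, we may assume $\nu\le C_0\delta$ and restrict to $0\le x\le C_0\delta^2$.

Let $U$ be one of the $O(|\log h|^2)$ resulting pieces of $\Pp$, and $K=UU^*$. The Airy--Poisson formula $\sum_k\dirac(A-A_k)=\frac1{2\pi}\partial_AL\sum_ne^{-inL}$ gives
\begin{equation}\label{poisson}
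K=\sum_{n\in\mathbb Z}V_n,\qquad V_n=\K_\nu\,e^{-inL}\mathfrak b\,\K_\nu^*,
\end{equation}
where $\mathfrak b$ is supported in $A\sim\delta^2$ and has bounded derivatives in $(\rho,A/\delta^2)$.

\begin{lemma}\label{short}
The kernel of $V_n$ is negligible, summably in $n$, unless
\[
1+|n|\sim1+|y-\tilde y|/\delta\sim1+|t-\tilde t|/\delta
\]
and, when these numbers are large, case (2) of Lemma \ref{geom} holds.
\end{lemma}

\begin{proof}
If $|y-\tilde y|\ge\delta$, integration by parts in $\vt$ removes case (1). The $\rho$-derivative of the phase at fixed $\omega$ is $t-\tilde t+\phi-\tilde\phi+O(\delta^2|y-\tilde y|+\delta^3)$, which gives the second relation. The $A$-derivative is $\rho(\partial_A(\phi-\tilde\phi)-2n\sqrt A(1+o(1))+O(\delta))$. Where the first relation fails, each integration by parts in $A$ gains $h/(\delta^3\langle n\rangle)\le h^\eps/\langle n\rangle$.
\end{proof}

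So on a time interval of length $O(\delta)$ only $O(1)$ terms of \eqref{poisson} matter, and $U$ obeys the same bounds as $\K_\nu$. The proof of Lemma \ref{short} did not use the decomposition in $\nu$, and the multipliers $\mathfrak b$ have a bounded sum over $\delta$. Together with the bound for low modes, this shows that
\begin{equation}\label{h13}
\text{if $\vs>0$, the estimate with constant $Ch^{-\beta}$ holds on time intervals of length $h^{1/3}$.}
\end{equation}

\section{Dispersion and space-time $L^2$ estimates}\label{secker}

Fix large constants $C_0\ll C_1\ll C_2$. We restrict all kernels to $t\in I$, $\tilde t\in\tilde I$, where $I,\tilde I$ are intervals of length $s\in[C_2\delta,1]$ at distance $\sim s$. Put
\[
N=\frac s\delta,\qquad m=\frac\nu\delta,\qquad b=\frac\delta N,\qquad \Lambda=\frac{b^3}h,\qquad D=h^{-d}\Big(\frac hs\Big)^{\frac{d-1}2}.
\]
So $D$ is the free dispersive bound and $|n|\sim N$. We have $sb=\delta^2$. From $\delta\le1/N$ and $h\le\nu^3$,
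\begin{equation}\label{room}
s/h\ge(N/m)^3,\qquad s/h\ge N^6\Lambda.
\end{equation}
We call the time \emph{long} if $Nm\ge C_1$, and \emph{intermediate} otherwise.

\subsection{Localization of the reflected waves}
By Lemma \ref{short} we can apply stationary phase in $\vt$, which gives a factor $(h/s)^{(d-2)/2}$. The terms $\sigma xe$ and $\tilde\sigma\tilde x\tilde e$ are small perturbations of $\phi-\tilde\phi$. Expanding the critical value in them, we obtain the phase $\rho\Psi$, with
\[
\Psi=t-\tilde t+W(A)+\frac{\sigma^3-\tilde\sigma^3}3-\sigma\zeta(A)+\tilde\sigma\tilde\zeta(A)+\delta^2bR,\qquad R=O(\sigma^2+\tilde\sigma^2).
\]
Here $\zeta,\tilde\zeta$ are the values of $Z,\tilde Z$ at $\vt_c(A)$. The functions $W/s$, $(\zeta-A)/\delta^2$, $(\tilde\zeta-A)/\delta^2$ and $R$ have bounded derivatives in $A,\sigma,\tilde\sigma$ and in the \emph{slow variables} $x/\delta^2$, $\tilde x/\delta^2$, $y/s$, $\tilde y/s$.

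If $Nm^2\lesssim1$, then $|n|\lesssim\delta^3/h$, and $\exp(-in(L-\frac43\omega^{3/2}))$ can be put in the amplitude. Then
\begin{equation}\label{Vn}
V_n=h^{-d-1}\Big(\frac hs\Big)^{\frac{d-2}2}\int e^{i\rho\Psi_n/h}\,\mathfrak a\;dA\,d\sigma\,d\tilde\sigma\,d\rho,\qquad \Psi_n=\Psi-\tfrac43nA^{3/2},
\end{equation}
where $\mathfrak a$ has bounded derivatives in $(\rho,A/\delta^2,\sigma/\nu,\tilde\sigma/\nu)$.

\begin{lemma}\label{loc}
Assume $Nm^2\lesssim1$ and put $f=h^{-\eps}(m+Nm^2)$. Then $V_n(z,\tilde z)$ is negligible unless, for some $A\sim\delta^2$,
\begin{equation}\label{rel}
|\zeta|+|\tilde\zeta|\lesssim\delta^2f/N,\qquad |W'-2n\sqrt A|\lesssim\delta f,\qquad |t-\tilde t+W-\tfrac43nA^{3/2}|\lesssim\delta^3f.
\end{equation}
The last condition is imposed only if $f\le1$. For given $z,\tilde z$, two such values of $n$ differ by $O(f)$.
\end{lemma}

\begin{proof}
We have $\partial_\sigma\Psi_n=-\zeta+O(\nu^2+b\nu)$ and $\delta^2f/N=h^{-\eps}(\nu^2+b\nu)$. As $\nu^3\ge h$, integration by parts in $\sigma,\tilde\sigma$ lets us impose the first condition by a smooth cutoff. It confines $A$ to an interval of length $O(\delta^2f/N)$, on which $W'-2n\sqrt A$ varies by $O(\delta f)$. If the second condition fails, each integration by parts in $A$ gains $hN/(\delta^3f^2)\le h^{2\eps}$. If it holds and the third fails, then $|\Psi_n|\gtrsim\delta^3f\gtrsim h^{1-\eps}$, and we integrate by parts in $\rho$. The last claim follows from the first two conditions.
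\end{proof}

We write $z\sim_n\tilde z$ when \eqref{rel} and the conditions of Lemma \ref{short} hold, and $z\sim\tilde z$ when this is true for some $n$.

\subsection{Long times}

\begin{prop}\label{long}
If $Nm\ge C_1$, then $|K|\lesssim D/m$ and $\|V_n\|_{L^2\to L^2}\lesssim\nu$.
\end{prop}

\begin{proof}
The second bound is Lemma \ref{free}(1). For the first we use the sum over modes,
\[
K=h^{-d}\delta^{-1}(h/s)^{\frac{d-2}2}\sum_{k\sim\delta^3/h}\int e^{i\rho\Psi/h}\,\mathfrak a\,\big|_{A=A_k}\,d\sigma\,d\tilde\sigma\,d\rho.
\]
With $(\sigma,\tilde\sigma)=\nu(S,\tilde S)$, the part of $\Psi$ that depends on these variables is
\[
\nu^3\big((S^3-\tilde S^3)/3-S\zeta/\nu^2+\tilde S\tilde\zeta/\nu^2+O(\delta^2)\big).
\]
Either $|S|,|\tilde S|\sim1$ and its Hessian is nondegenerate, or $\nu^3=h$. In both cases the integral in $(\sigma,\tilde\sigma)$ is a sum of at most two terms $(h/\nu)e^{i\rho\nu^3\mathcal E(A)/h}\mathfrak a_1$, from the stationary and the nonstationary regions. Here $\mathcal E,\mathfrak a_1$ have bounded derivatives in $(\rho,A/\nu^2)$, and $\mathfrak a_1$ is rapidly decreasing in $\zeta/\nu^2$. In particular $\mathfrak a_1$ has bounded variation along $A=A_k(\rho)$.

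Let $G=W+\nu^3\mathcal E$. Then $|G'|\sim s$, and $|AG''|\lesssim\delta^2s+\delta^2/\nu\ll s$ because $Nm\ge C_1$. By \eqref{rho2} and van der Corput's lemma, the integral in $\rho$ is $O((h/(\delta^2s))^{1/2})$. Summing absolute values,
\[
|K|\lesssim h^{-d}\delta^{-1}\Big(\frac hs\Big)^{\frac{d-2}2}\,\frac{\delta^3}h\,\frac h\nu\,\Big(\frac h{\delta^2s}\Big)^{1/2}=\frac Dm.\qedhere
\]
\end{proof}

\subsection{Intermediate times}
This is where the caustics of \cite{ILP1,ILLP} occur. Put $\tau=Nm=\nu/b$, so that $\Lambda^{-1/3}\le\tau\le C_1$.

\begin{prop}\label{inter}
If $Nm\le C_1$, then $V_n=\sum_\kappa V_{n,\kappa}+O(h^\infty)$, where $\kappa$ is dyadic, $\Lambda^{-1/2}\lesssim\kappa\lesssim1$, and
\[
|V_{n,\kappa}|\lessapprox DN\kappa^{-1/2},\qquad \|V_{n,\kappa}\|_{L^2\to L^2}\lesssim b\kappa .
\]
Lemma \ref{loc} holds for $V_{n,\kappa}$ with $f=h^{-\eps}/N$. In particular $|K|\lessapprox DN\Lambda^{1/4}$. If $\tau\ge N^{-1/2}$, then also $|K|\lessapprox DN\Lambda^{1/6}\tau^{-1/3}$.
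\end{prop}

\begin{proof}
\emph{Step 1: normal form.} Taking adjoints, we may assume $n>0$. We have $\partial_A^2\Psi_n\sim-1/b$, and $V_n$ is negligible unless $W'(A_0)=2n\sqrt{A_0}$ for some $A_0\sim\delta^2$. Set
\[
A=A_0+b^2\alpha,\quad(\sigma,\tilde\sigma)=b(S,\tilde S),\quad (X,\tilde X)=b^{-2}(\zeta,\tilde\zeta)(A_0),\quad\cc=\frac{\sqrt{A_0}}{nb}\sim1.
\]
Up to a constant, $b^{-3}\Psi_n=\frac{S^3-\tilde S^3}3-XS+\tilde X\tilde S-\alpha(S-\tilde S)-\frac{\alpha^2}{2\cc}+O(N^{-2})$ for bounded $\alpha$. After stationary phase in $A$,
\begin{gather*}
V_n=DN\Lambda\int e^{i\rho\Lambda\psi}\,\mathfrak a\;dS\,d\tilde S\,d\rho,\\
\psi=\text{const}+\frac{S^3-\tilde S^3}3-XS+\tilde X\tilde S+\frac\cc2(S-\tilde S)^2+N^{-2}R_1.
\end{gather*}
The functions $R_1$, $\cc$, $N^{-2}X$ and $N^{-2}\tilde X$ have bounded derivatives in $S,\tilde S$ and the slow variables. The \emph{fast variables} $x/b^2$, $y/b$, $\tilde x/b^2$, $\tilde y/b$ are $N^2$ times the slow ones. In the fast variables, therefore,
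\begin{equation}\label{lip}
X,\tilde X\text{ are Lipschitz, and the Hessian of $\psi$ has Lipschitz constant }O(N^{-2}).
\end{equation}

If $\Lambda\le h^{-3\eps}$ we take the single piece $V_{n,1}=V_n$. The trivial bound on the integral and Lemmas \ref{free} and \ref{loc} give all the claims. Let $\Lambda\ge h^{-3\eps}$. Then $V_n$ is negligible unless $|X|,|\tilde X|\lesssim1$. The form of $\psi$ is invariant under $(S,\tilde S)\mapsto(-\tilde S,-S)$. Exchanging the roles of the two points if necessary, we may assume $S\ge-C\Lambda^{-1/3}$ on the support, so that $\psi_{SS}\sim1$ there.

Let $S_c(\tilde S)$ be the critical point in $S$, $g(\tilde S)$ the critical value, and $p=1+2S_c/\cc$. With errors $O(N^{-2})$ we have $S_c'=1/p$ and
\begin{equation}\label{g}
g''=\cc-2\tilde S-\cc/p,\qquad g'''=-2+2/p^3,\qquad g''''=-12/(\cc p^5).
\end{equation}
We define $g$ on the interval of bounded $\tilde S$ where $p\ge p_*$. The constant $p_*>0$ is so small that $g''\le-10$ when $p\le2p_*$. Stationary phase in $S$ gives
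\begin{equation}\label{oneD}
V_n=DN\Lambda^{1/2}\int e^{i\rho\Lambda g}\,\mathfrak a_1\,d\tilde S\,d\rho+O(h^\infty).
\end{equation}
Here $\mathfrak a_1$ has bounded variation in $\tilde S$, and is supported where $(S_c,\tilde S)$ lies in the original support.

Suppose $\tau\ge N^{-1/2}$. On a dyadic piece $S_c\sim\tau$, so $|g'''|\gtrsim\tau$ and the integral in \eqref{oneD} is $O((\Lambda\tau)^{-1/3})$. On the piece $\nu=h^{1/3}$ it is $O(\Lambda^{-1/3})$, by the size of its support. With Lemma \ref{loc}, this proves the last claim.

\emph{Step 2: the pieces and their size.} Let $\kappa$ be dyadic, between $\kappa_0\sim h^{-\eps}\Lambda^{-1/2}$ and $1$. Partition space into cubes $Q$ of side $c\kappa$ in the fast variables, with $c$ small. Let $g_{Q\tilde Q}$ be the function $g$ at the centers of $Q$ and $\tilde Q$. For $(\x,\tilde\x)\in Q\times\tilde Q$, define $V_n^\kappa$ by inserting in the original integral for $V_n$ the factor
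\[
\chi\big(g''_{Q\tilde Q}(\tilde\sigma/b)/\kappa\big),\qquad \mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]},\quad\chi\in C_0^\infty.
\]
We set this factor to zero outside the domain of $g_{Q\tilde Q}$, and on pairs of cubes all of whose points were discarded above. It is smooth at scale $\kappa$ in $\tilde S$. It has bounded variation, since $g''$ is concave.

The pieces $V_{n,\kappa}$ are $V_n-V_n^1$, the differences $V_n^{2\kappa}-V_n^\kappa$, and $V_n^{\kappa_0}$. By \eqref{lip}, $g''_{Q\tilde Q}=g''+O(c\kappa)$ on the support of $\mathfrak a_1$. So $|g''|\gtrsim\kappa$ on every piece but the last, and van der Corput's lemma in \eqref{oneD} gives the bound $DN\kappa^{-1/2}$. For the last piece, $|g''''|\sim1$ confines $\tilde S$ to a set of measure $O(\kappa_0^{1/2})$, and $\Lambda^{1/2}\kappa_0^{1/2}\lessapprox\kappa_0^{-1/2}$. The proof of Lemma \ref{loc} applies with $\nu$ replaced by $b$, because $\Lambda\min(\kappa,\tau)\ge1$.

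\emph{Step 3: $\|V_n^\kappa\|_{L^2\to L^2}\lesssim b\kappa$.} Return to the integral in $(\xi,\sigma,\tilde\sigma)$, whose phase is $\rho(t-\tilde t+\Theta)$ with $\Theta=\Phi-\tilde\Phi-\frac43nA^{3/2}$. We insert, in this order, smooth cutoffs to
\begin{equation}\label{cuts}
|\partial_\vt\Theta|\lesssim\kappa b,\qquad|\partial_A\Theta|\lesssim\kappa b,\qquad|\partial_\sigma\Theta|+|\partial_{\tilde\sigma}\Theta|\lesssim\kappa b^2,
\end{equation}
with $\Theta$ evaluated at the centers. Inside the cubes, these derivatives vary by less than the right hand sides. The errors are therefore negligible. Indeed, an integration by parts in $\vt$ gains $hs/(\kappa b)^2\le(\kappa^2\Lambda)^{-1}$. One in $A$ gains $(\kappa^2\Lambda)^{-1}$, and one in $\sigma$ or $\tilde\sigma$ gains $(\kappa\min(\kappa,\tau)\Lambda)^{-1}$. All these gains are $O(h^\eps)$.

Let $\Sigma_{Q\tilde Q}$ be the support of all the cutoffs. They do not depend on the position inside the cubes. So, up to negligible terms,
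\[
|\langle V_n^\kappa F,G\rangle|\lesssim\sum_{Q,\tilde Q}\int_{\Sigma_{Q\tilde Q}}|\J^*(\mathbf 1_QG)(\xi,\sigma)|\,|\J^*(\mathbf 1_{\tilde Q}F)(\xi,\tilde\sigma)|\,d\xi\,d\sigma\,d\tilde\sigma .
\]
We use Schur's test and the boundedness of $\J$. It suffices to show that, for fixed $(\xi,Q,\sigma)$, there are $O(1)$ possible cubes $\tilde Q$ and $\tilde S$ lies in an interval of length $O(\kappa)$, and symmetrically.

Take two solutions $(\tilde Q,\tilde S)$, and denote differences between them by $[\,\cdot\,]$. By \eqref{cuts}, $[\partial_{(\vt,A)}\tilde\Phi]=O(\kappa b)$ and $[\tilde Z-\tilde\sigma^2]=O(\kappa b^2)$. Since $\partial_y\partial_{(\vt,A)}\phi_0$ is invertible and $\delta^2\le b$, the centers satisfy
\begin{equation}\label{centres}
|[\tilde y]|/b+|[\tilde x]|/b^2\lesssim|[\tilde S]|+\kappa.
\end{equation}
The first two conditions in \eqref{cuts} put $\vt$ and $A$ within $O(\kappa b/s)$ and $O(\kappa b^2)$ of their critical point. The third then gives $\psi_S=O(\kappa)$, that is, $S=S_c+O(\kappa)$. As $g''=O(\kappa)$, we find
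\[
\Gamma:=\psi_{\tilde S\tilde S}-\psi_{S\tilde S}^2/\psi_{SS}=\cc-2\tilde S-\frac{\cc^2}{\cc+2S}+O(N^{-2})=O(\kappa).
\]
Now $|\partial_{\tilde S}\Gamma|\sim1$. By \eqref{lip} and \eqref{centres}, $|[\tilde S]|\lesssim\kappa+N^{-2}|[\tilde S]|$. Hence $|[\tilde S]|\lesssim\kappa$, and \eqref{centres} leaves $O(1)$ cubes. The symmetric statement follows in the same way from $|\partial_S\Gamma|\sim1$.
\end{proof}

\section{Counting related points in dimensions three and four}\label{secinc}

In this section $f$ is at most a small constant, so that $z\sim_n\tilde z$ holds for at most one $n$. Let $\mm$ be a positive measure on $(I\cup\tilde I)\times\Omega$, of total mass $\mu$, whose projection on the time axis is at most $dt/s$. Thus $\mu\le2$. Pairs always have $t\in I$ and $\tilde t\in\tilde I$. We call $n$ \emph{popular} for $\tilde z$ if $\mm\{z:z\sim_n\tilde z\}\ge f^{9/16}$, and likewise for $z$.

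\begin{prop}\label{inc}
\begin{enumerate}
\item If $d=3$, then $(\mm\otimes\mm)\{z\sim\tilde z\}\lessapprox\mu^{5/4}(f^{1/2}+N^{-3/4})$.
\item Let $d=4$ and $f\ge1/N$. The pairs such that $z\sim_n\tilde z$, with $n$ unpopular for $z$ or for $\tilde z$, have measure $\lessapprox\mu f^{3/16}$.
\end{enumerate}
\end{prop}

We use Yomdin's theorem \cite{Yo}: if $P$ is a polynomial of degree $k$ on the unit cube of $\R^j$, then $P(\{|\nabla P|\le\eta\})$ is covered by $C(j,k)$ intervals of length $\eta$.

\begin{lemma}\label{sard}
Let $\varphi_0,\dots,\varphi_k$ be bounded in $C^\infty$ on a neighborhood, of fixed size, of a bounded set $\Sigma$. Assume that at each point of $\Sigma$ we have $|\varphi_j-c_j|\le\eta_j$ for $j\ge1$, with constants $c_j$, and
\[
\Big|d\varphi_0-\sum_{j\ge1}a_j\,d\varphi_j\Big|\le\eta_0\quad\text{for some }|a_j|\le M_j.
\]
Assume also $\eta_j,M_j\in[h^C,h^{-C}]$ for $j\ge1$. Then $\varphi_0(\Sigma)$ is covered by $\lessapprox1$ intervals of length $\eta=\eta_0+\sum M_j\eta_j$.
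\end{lemma}

\begin{proof}
On each cube of side $h^\eps$, replace $\varphi_j$ by a Taylor polynomial $P_j$ of degree $O(1/\eps)$, with error $O(h^{3C})$ in $C^1$. Consider $P_0-\sum M_jv_j(P_j-c_j)$, with new variables $|v_j|\le1$. At a point of $\Sigma$ and $v_j=a_j/M_j$, its gradient is $O(\eta)$ and its value is $\varphi_0+O(\eta)$. Apply Yomdin's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inc}]
\emph{Step 1: coordinates.} Related points have $x,\tilde x\sim\delta^2$. Fix $\tilde z$. The equations $Z=\tilde Z=0$ and $\partial_\vt(\phi-\tilde\phi)=0$ determine $(x,\vt,A)=(x_*,\vt_*,A_*)$ as functions of $y$. At these values put
\[
\mathcal T=\partial_A(\phi-\tilde\phi),\qquad \sF=\frac1s\Big(t-\tilde t+\phi-\tilde\phi-\frac23A\mathcal T\Big),\qquad\sN=\frac{\mathcal T}{2N\sqrt A}.
\]
We regard $\sF,\sN,\vt_*$ as functions of $(t,y)/s$, in which their derivatives are bounded. Differentials and lengths of time sets refer to these coordinates. If $z\sim_n\tilde z$, then $x$, $\vt_c(A)$ and $A$ in \eqref{rel} are within $O(\delta^2f/N)$ of $x_*$, $\vt_*$ and $A_*$. Hence
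\begin{equation}\label{coarse}
|\sF|\lesssim\eta:=fN^{-3},\qquad|\sN-n/N|\lesssim f/N .
\end{equation}

We now differentiate. The equation $\tilde Z=0$ gives $dA_*=O(\delta^2)d\vt_*$. Also $dx_*=O(\delta^2)$ and $\partial_x\phi=O(\delta^2)$. We obtain
\begin{gather}
d\vt_*=\mathsf M\,d_y\partial_\vt\phi_0+O(\delta^2),\qquad d\sN=c_*\,d_y\partial_A\phi_0+O(1)\,d\vt_*+O(\delta^2),\label{dtheta}\\
d\sF=dt+d_y\big(\phi_0-\tfrac23A\partial_A\phi_0\big)+O(\delta^2)\,d\vt_*+O(\delta^4/s),\label{dF}
\end{gather}
where $c_*\sim1$ and the matrices $\mathsf M^{\pm1}$ are bounded. So $d\sF,d\sN,d\vt_*$ form a uniform basis.

Let $w\ge\eta$. Apply Lemma \ref{sard} with $\varphi_0=t/s$, for each of the $O(N)$ values of $n$. It shows that the points $z\sim\tilde z$ with $\vt_*$ in a given ball of radius $w$ have
\begin{equation}\label{narrow}
\mm\text{-measure}\ \lessapprox f+Nw.
\end{equation}
Exchanging $z$ and $\tilde z$ changes $\vt_*$ by $O(\eta)$, so \eqref{narrow} also holds with their roles reversed.

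\emph{Step 2: reduction to separated tuples.} Let $\mathcal G$ be a set of related pairs. Take $\tilde z_1,\dots,\tilde z_{d-1}$, with associated functions $\sF_j,\sN_j,\vt_j$. Let $\Sigma$ be the set of $z$ such that all $(z,\tilde z_j)$ lie in $\mathcal G$ and the $\vt_j$ are pairwise $w$-separated. Suppose that $\mm(\Sigma)\lessapprox\theta$ for all such tuples. We claim that
\begin{equation}\label{KST}
(\mm\otimes\mm)(\mathcal G)\lessapprox\mu\min(\mu,f+Nw)+\mu^{2-\frac1{d-1}}\theta^{\frac1{d-1}}.
\end{equation}
Indeed, let $\deg z=\mm\{\tilde z:(z,\tilde z)\in\mathcal G\}$. The points where $\deg z$ is at most a large multiple of the bound \eqref{narrow} give the first term. At the other points, at least half of the tuples of neighbors are separated. There $\int(\deg z)^{d-1}d\mm\lessapprox\mu^{d-1}\theta$, and H\"older's inequality gives the second term.

\emph{Step 3: $d=3$.} Take $w=CN^{-2}$ with $C$ large. By \eqref{dF}, on $\Sigma$,
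\[
\frac{d\sF_2-d\sF_1}{\vt_2-\vt_1}=d_y\partial_\vt\phi_0+O\big(|\vt_2-\vt_1|+\delta^2/w\big),
\]
and the error is small. By \eqref{dtheta}, $dt=O(w^{-1})d\sF_1+O(w^{-1})d\sF_2+O(1)d\sN_1$. Lemma \ref{sard} and \eqref{coarse}, for each value of $n_1$, give $\mm(\Sigma)\lessapprox N(\eta/w+f/N)\lesssim f$. Then \eqref{KST} gives (1), since $\min(\mu,f)\le(\mu f)^{1/2}$ and $\min(\mu,1/N)\le\mu^{1/4}N^{-3/4}$.

\emph{Step 4: $d=4$.} Take $w=f^{3/16}/N$, so that $\eta/w^2=f^{5/8}/N$. By symmetry, let $\mathcal G$ be the set of pairs whose $n$ is unpopular for $\tilde z$. Fix $z\in\Sigma$. Let $\mathsf S(\vt)$ be the value of $d_y(\phi_0-\frac23A\partial_A\phi_0)$ at the solution $A$ of $Z(\x,\vt,A)=0$. This map is $O(\delta^2)$-close in $C^\infty$ to a parametrization of the unit sphere. Its image is therefore a uniformly convex surface. By \eqref{rel}, \eqref{dtheta} and \eqref{dF},
\[
d\sF_j=dt+\mathsf S(\vt_j')+O(\eta),\qquad\vt_j'=\vt_j+O(\delta^2).
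\]
Here the term $O(\delta^2)d\vt_*$ is tangent to the surface up to $O(\delta^4)$, and has been absorbed in $\vt_j'$. We also used $\delta^4/s\le N^{-4}\le\eta$. Since $\delta^2\ll w$ and $\eta\ll w^2$,
\begin{equation}\label{indep}
\Big|\sum_{j=1}^3a_j\,d\sF_j\Big|\gtrsim w^2\max|a_j|\qquad(a_j\in\R).
\end{equation}
To see this, note that two coefficients, say $a_2$ and $a_3$, have the same sign. Testing against the affine function that defines the tangent plane at $\mathsf S(\vt_1')$ controls $w^2(|a_2|+|a_3|)$. The $dt$ component then controls $a_1$.

Let $v$ be a unit vector in the common kernel of the $d\sF_j$. Split $\Sigma$ into the part where $|d\sN_1(v)|\le\lambda=1/N$, and the parts where $|d\sN_1(v)|\sim\lambda$, for dyadic $1/N\le\lambda\lesssim1$. On each part, \eqref{indep} gives $d\sN_1=\sum O(w^{-2})d\sF_j+O(\lambda)$. By Lemma \ref{sard}, $n_1$ takes $\lessapprox N\lambda$ values there.

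On the first part this means $\lessapprox1$ values, all unpopular for $\tilde z_1$. So that part has measure $\lessapprox f^{9/16}$. On the other parts,
\[
dt=O(\lambda^{-1})\,d\sN_1+\sum O(\lambda^{-1}w^{-2})\,d\sF_j .
\]
By Lemma \ref{sard}, each value of $n_1$ accounts for a time set of length $\lessapprox f^{5/8}/(N\lambda)$. Altogether $\mm(\Sigma)\lessapprox f^{9/16}+f^{5/8}\lesssim f^{9/16}$, and \eqref{KST} gives (2).
\end{proof}

\section{Strichartz estimates}\label{secstr}

\subsection{Reduction to finitely many pairs}
We first prove that $\|U\|_{\ell^2L^2\to L^qL^r}\lessapprox h^{-\beta-\ell}$. The exponent $\beta+\ell$ is piecewise affine in $(1/q,1/r)$. The pairs $(\infty,2)$ and $(\infty,\infty)$ follow from Lemmas \ref{free} and \ref{short}. By interpolation it remains to treat the following pairs:
\[
\begin{array}{ll}
d=2:\ (4,\infty),\ (5,\infty);&\quad d=3:\ (4,4),\ (2,\infty),\ (\frac94,\infty);\\[3pt]
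d=4:\ (\frac83,4),\ (2,6),\ (2,\frac{46}7),\ (2,\infty);&\quad d\ge5:\ (2,\frac{2(d-1)}{d-3}),\ (2,\infty).
\end{array}
\]
As in \cite{KT}, apply a Whitney decomposition in $(t,\tilde t)$ to $\|U^*F\|^2=\langle KF,F\rangle$. The part $|t-\tilde t|\lesssim\delta$ is covered by Lemmas \ref{free} and \ref{short}. The rest is a sum over pairs $I,\tilde I$ as in Section \ref{secker}. Since $q'\le2$, it suffices to prove for each of them that
\begin{equation}\label{goal}
\mathcal B:=|\langle K\mathbf 1_{\tilde I}F,\mathbf 1_IF\rangle|\lessapprox h^{-2\beta-2\ell}\|F\|^2_{L^{q'}(I\cup\tilde I;L^{r'})}.
\end{equation}
We measure bounds for $\mathbf 1_IK\mathbf 1_{\tilde I}:L^{q'}L^{r'}\to L^qL^r$, or for $\mathcal B/\|F\|^2$, by their ratio $\Ll(q,r)$ to
\[
D^{1-2/r}s^{2/q}=h^{-2\beta}(h/s)^{2\vs}.
\]
Thus \eqref{goal} follows from $\Ll\lessapprox(s/h)^{2\max(\vs,\vs_0)}$. By H\"older's inequality in time, an operator bound for $\Ll(q,r)$ remains valid when $q$ decreases.

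By Propositions \ref{long} and \ref{inter}, $K$ is a sum of $\lessapprox1$ operators $K^\sharp=\sum_{|n|\sim N}V_n^\sharp$ with
\[
|K^\sharp|\lessapprox DM_\infty,\qquad N\|V_n^\sharp\|_{L^2\to L^2}\lesssim sM_2 .
\]
Here $(M_\infty,M_2)=(1/m,m)$ for long times, and $(N\kappa^{-1/2},\kappa/N)$ for intermediate times.

\subsection{The pairs with $r\le4$, and $(2,\infty)$ for $d\ge4$}
In both regimes $M_2\lesssim1$ and $M_2M_\infty\lesssim1$. Interpolation gives $\Ll(r,r)\lessapprox1$ for $2\le r\le4$, and so $\Ll(q,r)\lessapprox1$ for $q\le r\le4$. This covers $(4,4)$, $(\frac83,4)$, and $(2,\frac{2(d-1)}{d-3})$ for $d\ge5$. By \eqref{room}, $M_\infty\lesssim(s/h)^{1/4}$. This covers $(2,\infty)$ for $d\ge4$, where $2\vs\ge1/2$.

\subsection{Dimension two}
Let $4\le q\le5$ and $r=\infty$, so that $2\ell=\frac13(\frac5q-1)$. Interpolating in Lemma \ref{free} gives $\|\K_\nu\|^2\lesssim h^{-2\beta}\nu^{1-4/q}$. For intermediate times, $N^2\nu=Nms\lesssim1$. Adding the estimates on $O(N)$ intervals of length $\delta$, we get \eqref{goal} with constant
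\[
N^{2/q}\nu^{1-4/q}h^{-2\beta}\lesssim\nu^{1-5/q}h^{-2\beta}\le h^{-2\beta-2\ell}.
\]
For long times, Lemma \ref{free}(3) applied to the $O(N)$ terms of \eqref{poisson} gives $\Ll(2,\infty)\lessapprox N(\nu/s)^{1/2}=(Nm)^{1/2}$. Interpolate with $\Ll(\infty,\infty)\lesssim1/m$. As $Nm\ge1$ and $q\ge4$, \eqref{room} gives
\[
\Ll(q,\infty)\lessapprox(Nm)^{\frac2q-\frac12}(N/m)^{\frac12-\frac1q}\le(s/h)^{\frac13(\frac12-\frac1q)}=(s/h)^{2\vs_0}.
\]

\subsection{Dimension three}
Let $2\le q\le9/4$ and $r=\infty$. The kernel $K$ is polynomially bounded. So, before the Whitney decomposition and at a logarithmic cost, we may reduce to the case where $\|F(t)\|_1$ is either $0$ or in $[\frac12,1]$. Let $\mm=s^{-1}|F|\,dt\,d\x$ on $I\cup\tilde I$, and write $\mathcal B=Ds^2\mathcal B_0$. Since $2/q'\le10/9$ and $2\vs_0=1/9$, it suffices to show that
\begin{equation}\label{goal3}
\mathcal B_0\lessapprox(s/h)^{1/9}\mu^{10/9}.
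\end{equation}
When $f$ is not small, the trivial bound $\mu^2$ replaces Proposition \ref{inc}(1).

For long times we have $1/N\le f\lessapprox Nm^2$. Propositions \ref{long} and \ref{inc} give
\[
\mathcal B_0\lessapprox m^{-1}\min(1,f)^{1/2}\mu^{5/4}\le m^{-1}f^{1/3}\mu^{5/4}\lessapprox(N/m)^{1/3}\mu^{5/4},
\]
and \eqref{goal3} follows from \eqref{room}.

For intermediate times we have $f\lessapprox\tau/N$. Propositions \ref{inter} and \ref{inc} give
\[
\mathcal B_0\lessapprox N^{1/2}\Lambda^{1/6}\mu^{5/4}\ \text{ if }\tau\ge N^{-1/2},\qquad \mathcal B_0\lessapprox N^{1/4}\Lambda^{1/4}\mu^{5/4}\ \text{ otherwise}.
\]
On the other hand, by Lemma \ref{free}(2), each $V_n$ maps $L^2L^1$ to $L^2L^\infty$ with norm $\lessapprox h^{-2}=Ds$. Hence $\mathcal B_0\lessapprox N\mu$. Take the geometric mean, giving this last bound the weight $1/3$ in the first case and $5/9$ in the second. In both cases $\mathcal B_0\lessapprox N^{2/3}\Lambda^{1/9}\mu^{10/9}$, and \eqref{goal3} follows from \eqref{room}.

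\subsection{Dimension four}
Let $q=2$ and $6\le r\le46/7$. As above, we may assume $|F|\sim\mathbf 1_E$, where all nonempty time slices of $E$ have volume in $[V/2,V]$. Let $\mm=(sV)^{-1}\mathbf 1_E\,dt\,d\x$ on $I\cup\tilde I$. For each $K^\sharp$, the form $\mathcal B$ is $\lessapprox\min(B_2,B_\infty)$, where
\[
B_2=M_2\,s^2V\mu,\qquad B_\infty=DM_\infty(sV)^2\mu .
\]
Use Lemma \ref{loc} with $f\sim h^{-\eps}Nm^2$ for long times, and with $f=h^{-\eps}/N$ for intermediate times. In both cases $f\ge1/N$.

Suppose that $f$ is small. Let $E_n$ and $\tilde E_n$ be the parts of $E$, over $I$ and $\tilde I$, where $n$ is popular. Each point lies in $O(f^{-9/16})$ of these sets. So
\[
\sum_n|\langle V_n^\sharp\mathbf 1_{\tilde E_n}F,\mathbf 1_{E_n}F\rangle|\lesssim N^{-1}f^{-9/16}B_2\le f^{7/16}B_2 .
\]
At each pair of points only one $V_n^\sharp$ matters, so $|V_n^\sharp|\lessapprox DM_\infty$. By Proposition \ref{inc}(2), the remaining pairs contribute $\lessapprox f^{3/16}B_\infty$. Therefore
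\begin{align*}
\mathcal B&\lessapprox\min(f^{7/16}B_2,B_\infty)+\min(B_2,f^{3/16}B_\infty)\\
&\le\big(f^{\frac7{8r}}+f^{\frac3{16}(1-\frac2r)}\big)B_2^{2/r}B_\infty^{1-2/r}\lesssim f^{\frac13(1-\frac4r)}B_2^{2/r}B_\infty^{1-2/r}.
\end{align*}
The last step uses $r\le53/8$ for the first term and $r\le46/7$ for the second. The final bound is trivially true if $f\gtrsim1$. It says that $\Ll\lessapprox f^{\frac13(1-\frac4r)}M_2^{2/r}M_\infty^{1-2/r}$.

For long times this is $\lessapprox(N/m)^{\frac13(1-\frac4r)}$. For intermediate times it is
\[
\lessapprox N^{\frac23(1-\frac4r)}\kappa^{\frac3r-\frac12}\lesssim N^{\frac23(1-\frac4r)}\Lambda^{\frac14(1-\frac6r)}\lesssim(N^6\Lambda)^{\frac19(1-\frac4r)},
\]
because $r\le38/5$. By \eqref{room}, both are $\lesssim(s/h)^{\frac19(1-\frac4r)}=(s/h)^{2\vs_0}$.

This proves \eqref{goal} in all cases. Summing over $\delta$ and $\nu$ gives the first claim of Theorem \ref{main}.

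\subsection{Removing $\eps$}
Let $\vs>\vs_0$. Apply the $TT^*$ argument and the Whitney decomposition to $\varkappa(-h^2\Delta)e^{it\sqrt{-\Delta}}$ on $[0,T_0]$. The part $|t-\tilde t|\lesssim h^{1/3}$ has norm $O(h^{-2\beta})$ by \eqref{h13}.

Consider a piece with $s\ge h^{1/3}$. We have just shown that its norm is $\lessapprox h^{-2\beta}$ on the polygon $\{\vs\ge\vs_0\}$. By \eqref{disp}, its norm is $\lesssim h^{-2\beta}(h/s)^{1/4}\le h^{-2\beta+1/6}$ at $(\infty,\infty)$, and also at $(2,\infty)$ if $d\ge4$. Our point $(1/q,1/r)$ is a convex combination of one of these two, with positive weight, and of a point of the polygon. We use the first if $q>2$ and the second if $q=2$. Interpolation gains a fixed power of $h$, which absorbs $h^{-C\eps}$ and the sum over $s$. Theorem \ref{main} is proved.

\section{Counterexamples}\label{seccex}

We prove Theorem \ref{optimal}, and may assume $\ell>0$. Take $\rho_0=3/2$ and a cutoff $\chi\ge0$ with small support, equal to one near $0$. We use
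\[
u=\sum_{n\in\mathbb Z}u_n,\qquad u_n=\K(e^{-inL}F),
\]
with $F$ supported in $|A-\delta^2|\lesssim h^{2/3}$ and $\delta\gg h^{1/3}$. By the Airy--Poisson formula, $u=\Pp c$. The $A_k$ have spacing $\sim h/\delta\ll h^{2/3}$, so $\|c\|\lesssim\|F\|_2$ for the functions $F$ below. Hence $\|u(t)\|_2\lesssim\|F\|_2$ by Lemmas \ref{free} and \ref{short}.

For small $|t|$, nonstationary phase in $(\rho,\vt,\sigma)$ shows that $u$ is negligible where the spatial cutoff in $a$ varies. So $u$ is a solution on $\Omega$, up to negligible errors. Its time frequencies are close to $3/(2h)$. Expanding in eigenfunctions, we see that it agrees, up to a negligible error in $L^\infty L^2$, with a wave of the type defining $\mathcal C(h)$. It remains to bound $|u|$ from below on large sets.

Below, $c>0$ is small and $|n|\le c/\delta$. The quantities
\[
Z,\qquad T=t+\phi-\tfrac43n\delta^3,\qquad Y=\partial_\vt\phi,\qquad \partial_A\phi-2n\delta
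\]
are evaluated at $(\vt,A)=(0,\delta^2)$. We work where $|Z|\le ch^{2/3}$ and $|\partial_A\phi-2n\delta|\ll\delta$. There the integral in $\sigma$ is $h^{1/3}$ times a nearly constant, nonvanishing Airy factor. For $n'\ne n$, the $A$-derivative of the phase of $u_{n'}$ is $\gtrsim\delta|n-n'|$, and its amplitude varies at scale $h^{2/3}$. So $u=u_n+O(h^\infty)$ there. In both examples $nh/\delta^3\to0$, so $nL$ may be replaced by $\frac43n\omega^{3/2}$ plus a constant.

\subsection{Dimension two}
As in \cite{ILP3}, let $\delta=h^{1/6}$ and $F=\chi(\rho-\frac32)\chi(h^{-2/3}(A-\delta^2))$. Then $\|F\|_2\sim h^{1/3}$. The quadratic term of the phase in $A-\delta^2$ is $O(h^{4/3}(1+|n|/\delta))=O(ch)$. So the integral for $u_n$ does not oscillate on the set
\[
|Z|\le ch^{2/3},\qquad|T|\le ch,\qquad|\partial_A\phi-2n\delta|\le ch^{1/3},
\]
and $|u|\sim h^{-1/2}$ there. This set has slices of area $\sim h^{5/3}$ during a time $\sim h^{1/3}$. The $\sim h^{-1/6}$ values of $n$ give disjoint time intervals. Hence
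\[
\mathcal C(h)\gtrsim h^{-\frac56+\frac5{3r}+\frac1{6q}}=h^{-\beta-\ell}.
\]

\subsection{Dimensions three and four}
Let $\mathbf c(\varrho)$, for small $|\varrho|$, be a plane arc with unit speed, curvature $\cos^{-3}\varrho$ and inner normal $\mathbf n(\varrho)$. A small piece of the hypersurface
\[
\big\{\big(\mathbf c(\varrho)+\tfrac12\cos^3\!\varrho\,|w|^2\,\mathbf n(\varrho),\ w\big):\ w\in\R^{d-2}\big\}\subset\R^2\times\R^{d-2}
\]
extends to the boundary of a smooth strictly convex body $\Omega$. By symmetry, the arc is a geodesic of $\partial\Omega$. By the Gauss equation, its normal Jacobi fields solve $J''+J=0$.

Let $\eta_0$ be its direction at $\varrho=0$. Differentiating \eqref{eik} at $\vt=A=0$, we find along the arc
\[
\partial_\vt\phi_0=0,\qquad\frac d{d\varrho}\partial_A\phi_0=-\frac{e^2}2,\qquad\frac d{d\varrho}\partial_{\vt_i}\partial_{\vt_j}\phi_0=-\langle d\partial_{\vt_i}\phi_0,d\partial_{\vt_j}\phi_0\rangle .
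\]
The forms $d\partial_{\vt_j}\phi_0$ are dual to normal Jacobi fields $J_j$ with $J_j'=(\nabla^2\phi_0)J_j$. After a linear change of $\vt$, the $J_j(0)$ are orthonormal eigenvectors of $\nabla^2\phi_0$, with eigenvalues $s_j$. Then the $J_j$ stay orthogonal, with lengths $\cos\varrho+s_j\sin\varrho$. With $\mathfrak t=\tan\varrho$ and $k_0=2^{-2/3}$, we get
\begin{equation}\label{match}
\partial_A\phi_0=-2k_0^2\,\mathfrak t,\qquad\partial_\vt^2\phi_0=\operatorname{diag}\Big(\frac{-\mathfrak t}{1+s_j\mathfrak t}\Big).
\end{equation}

Take $\delta=h^{2/9}$ and $v=k_0(A-\delta^2)/\delta$, and let
\[
F=\chi(\rho-\tfrac32)\,\chi(h^{-4/9}v)\prod_{j\ge2}\chi(h^{-1/2}\vt_j)\int e^{-i\rho(p(\vt_1-v)+s_1p^2/2)/h}\chi(h^{-4/9}p)\,dp .
\]
We may cut $F$ off to $|\vt_1|\lesssim h^{4/9}$. By Plancherel in $\vt_1$, $\|F\|_2^2\sim h^{\frac23+\frac{d-3}2+1+\frac49}$.

For each $n$, define $\varrho$ by $-2k_0^2\mathfrak t=2n\delta$. Consider points within $O(\delta)$ of $\mathbf c(\varrho)$, and put $Y_0=\delta(\partial_A\phi-2n\delta)/k_0$. The quadratic term of $-\frac43nA^{3/2}$ is $-\frac n{2\delta}(A-\delta^2)^2=\frac12\mathfrak tv^2$. By \eqref{match}, the phase of $u_n$ after integration in $\sigma$ is $\rho$ times
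\[
T+Y_0v+Y\cdot\vt+\frac{\mathfrak t}2v^2-\frac{\mathfrak t\,\vt_1^2}{2(1+s_1\mathfrak t)}-p(\vt_1-v)-\frac{s_1}2p^2+O(ch).
\]
The remainder consists of the terms in $\vt_j^2$, $j\ge2$, and of terms of size $O(h^{10/9})$. It can be put in the amplitude. The dependence of $Z$ on $\vt$ is $O(h^{8/9})$, which does not affect the Airy factor.

Stationary phase in $(p,\vt_1)$ applies, with large parameter $h^{-1/9}$, and gives a factor $h$. The critical point is $p=-\mathfrak tv+(1+s_1\mathfrak t)Y_1$, $\vt_1=v-s_1p$. The critical value is
\[
T'+Y'v+\sum_{j\ge2}Y_j\vt_j,\qquad T'=T-\tfrac12s_1(1+s_1\mathfrak t)Y_1^2,\qquad Y'=Y_0+(1+s_1\mathfrak t)Y_1 .
\]
It is linear in $v$ for every $n$: the two dispersions have cancelled. So the remaining integral does not oscillate on the set
\[
|Z|\le ch^{2/3},\quad|T'|\le ch,\quad|Y'|\le ch^{5/9},\quad|Y_j|\le ch^{1/2}\ (j\ge2),\quad|Y_1|\le ch^{4/9}.
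\]
There $|u|\sim h^{-\frac{d+1}2+\frac13+\frac23+\frac{d-3}2+1}=1$.

At fixed $t$, the functions $Z,T',Y'$ and $Y_j$ $(j\ge2)$ are coordinates with Jacobian $\sim1$. So the first four conditions define a set of volume $V\sim h^{\frac{d+1}2+\frac29}$. On it the last condition amounts to $|\partial_A\phi-2n\delta|\lesssim c\delta$, which holds during a time $\sim\delta$. Taking the union over $n$, we get a set of times of measure $\sim1$. Since $\|F\|_2^2\sim h^{-1/9}V$,
\[
\mathcal C(h)\gtrsim h^{\frac1{18}}V^{\frac1r-\frac12}=h^{-\frac{d+1}2(\frac12-\frac1r)-\frac29(\frac14-\frac1r)}=h^{-\beta-\ell}.
\]
This completes the proof of Theorem \ref{optimal}.

\section{Index of notations}
\begin{itemize}
\item $\beta,\vs,\vs_0,\ell,\mathcal C(h)$: exponents and best constant, Section 1.
\item $\phi,Z,\Phi$ and $\rho,\vt,A,\sigma$: phases and their variables, Section \ref{secpar}.
\item $\J,\K,\K_\nu,\Pp,U,K,V_n$: operators, Section \ref{secpar}.
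\item $\delta,\nu$: sizes of $\sqrt A$ and $\sigma$, Section \ref{secpar}.
\item $s,N,m,b,\Lambda,D,\tau,\kappa$: time separation and derived scales, Section \ref{secker}.
\item $f$ and $\sim_n$: Lemma \ref{loc}. $\mm,\mu$: Section \ref{secinc}. $\Ll,M_2,M_\infty$: Section \ref{secstr}.
\end{itemize}

\end{document}
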